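\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Part}[1]{\medskip\noindent\textit{Part #1:}\ }
\newcommand{\Step}[1]{\smallskip\noindent\underline{Step #1}:\ }
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title{A Bernstein theorem for one-sided stable minimal hypersurfaces in $\R^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete, stable, minimally immersed hypersurface in $\R^5$ with Euclidean volume growth is a hyperplane, whether or not its normal bundle is assumed trivial. Curvature estimates follow for one-sided stable minimal immersions of bounded volume in manifolds of dimension at most five. In $\R^6$ and $\R^7$, we reduce the same assertion to the instability of cones over closed, non-orientable minimal hypersurfaces of spheres.
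\end{abstract}

\maketitle

\section{Introduction}

Let $M$ denote a connected $n$-manifold without boundary that is minimally immersed in $\R^{n+1}$. Its normal bundle is a real line bundle, isomorphic to the orientation bundle of $M$. The immersion is \emph{two-sided} when this bundle is trivial and \emph{one-sided} when it is not. Functions and tensors with values in the normal bundle will be called \emph{twisted}. The unit normal $\nu$ and the second fundamental form $A$ are examples. The immersion is \emph{stable} when
\begin{equation}\label{stab}
\int_M |A|^2f^2\le\int_M|\nabla f|^2
\end{equation}
for every compactly supported twisted function $f$. It has \emph{Euclidean volume growth} when the part of $M$ in the ball of radius $r$ about the origin has volume at most a constant multiple of $r^n$. (For complete immersions, Florit-Simon \cite{F} shows that intrinsic balls give an equivalent condition.)

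A complete, two-sided, stable minimal immersion is a hyperplane if $n\le6$. For $n=2$ this is a theorem of do Carmo and Peng \cite{dCP}, Fischer-Colbrie and Schoen \cite{FCS}, and Pogorelov \cite{Po}. Under the assumption of Euclidean volume growth it is due to Schoen, Simon and Yau \cite{SSY} for $n\le5$ and to Bellettini \cite{Be} for $n=6$. The growth assumption was removed for $n=3,4,5,6$ in \cite{CL}, \cite{CLMS}, \cite{Ma} and \cite{HLW} respectively.

These proofs use \eqref{stab} with functions that have a sign, such as cut-off functions and powers of $|A|$. No such function is available in the one-sided case, because a twisted function vanishes somewhere on each orientation reversing loop. Nor does stability pass to the orientation cover. Ros \cite{Ro} proved nonetheless that there is no complete, one-sided stable minimal surface in $\R^3$. Whether there are examples in higher dimensions is one of the open problems in Chodosh's survey \cite[\S13]{Ch}. Our main result is the one-sided counterpart of the Schoen--Simon--Yau theorem in $\R^5$.

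\begin{theorem}\label{main}
A complete, connected, stable minimal immersion $M^4\to\R^5$ with Euclidean volume growth is a hyperplane. In particular, it is not one-sided.
\end{theorem}

The same holds in lower dimensions, by taking products with $\R$. Section 7 derives the corresponding curvature estimate. In the next two dimensions we prove the following.

\begin{theorem}\label{red}
Let $n\in\{5,6\}$. Suppose that there is a complete, non-flat, stable minimal immersion $M^n\to\R^{n+1}$ with Euclidean volume growth. Then for some $m$ with $4\le m\le n-1$ there is a closed, non-orientable, minimally immersed $\Sigma^m\to S^{m+1}$ whose cone is stable.
\end{theorem}

We do not know whether such a $\Sigma$ exists, and we do not remove the growth hypothesis from Theorem \ref{main}.

The proof examines the tangent cones of a counterexample with least density, and it meets two difficulties. The first is that the theorems of Almgren \cite{Alm} and Simons \cite{Sim} on stable cones assume two-sidedness. We prove one-sided versions in $\R^4$ and $\R^5$. The test sections are built from harmonic 1-forms, as in Ros \cite{Ro}, Savo \cite{Sa} and Li \cite{Li}. Those sections are not sufficient by themselves, and we couple them to others through the second fundamental form.

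The second difficulty is that a tangent cone can be a union of hyperplanes with multiplicity, or a union of half-hyperplanes. The known sheeting theorems do not apply to one-sided immersions. We replace them by the observation that stability implies
\[
\int_M|d\Psi|^2\le2\int_M|D\Psi|^2 ,
\]
where $D$ is the hypersurface Dirac operator of Witten \cite{Wi}, acting on functions with values in the Clifford algebra. This inequality and the self-adjointness of $D$ prevent the sheets of $M$ from branching or merging at large scales. Solutions of $D\Psi=0$ are then used to count the necks that join the sheets, and to show that a limit of rescalings of $M$ lies in a slab. A scaling variation in the manner of Derrick \cite{De} excludes that limit. Dirac operators have been applied to the two-sided problem in \cite{St} and \cite{Sp}, by way of index theory. Two-sided stable hypersurfaces in slabs are covered by a theorem of Colding and Minicozzi \cite{CM}.

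\section{A counterexample of least density}

Here are the conventions. Balls $B_r(x)$ are Euclidean, $B_r=B_r(0)$, and an integral over a ball is taken over its preimage in $M$. The volume of the unit $n$-ball is $\omega_n$. The gradient and divergence along $M$ are $\nabla$ and $\dv$, and $\tau_1,\dots,\tau_n$ is a local orthonormal tangent frame. The standard basis of $\R^{n+1}$ is $\{\be_k\}$. We use freely the identity $\int\dv X=0$ for compactly supported $X:M\to\R^{n+1}$, the monotonicity formula, the mean value inequality and the Michael--Simon inequality; see \cite{Si}. We also use the compactness of minimal immersions with locally bounded volume and curvature \cite{Br}. A complete minimal immersion with Euclidean volume growth is proper, since its intrinsic unit balls have volume at least $\omega_n$.

For linear maps $B,B':T_xM\to\R^{n+1}$, put $\tr B=\sum_i\tau_i\cdot B\tau_i$ and
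\[
q(B,B')=\sum_i(\nu\cdot B\tau_i)(\nu\cdot B'\tau_i)+\tr B\,\tr B'-\sum_{i,j}(\tau_j\cdot B\tau_i)(\tau_i\cdot B'\tau_j).
\]
Write $q(B)$ for $q(B,B)$, and $I$ for the inclusion of $T_xM$. The second variation of volume along a compactly supported $X$ is $\int q(dX)$. Thus, if $M$ is stable,
\begin{equation}\label{q1}
\int q(dX)\ge0\qquad\text{and}\qquad\int q(I,dX)=(n-1)\int\dv X=0 .
\end{equation}
For a function $\chi$ and a vector field $Y$ there is the pointwise identity
\begin{equation}\label{q2}
q(d(\chi Y))=|\nabla\chi|^2|\nu\cdot Y|^2+q(dY,d(\chi^2Y)).
\end{equation}
Vector fields may have coefficients in an inner product space, in which case $q$ is summed over the components.

Let $\Cl$ denote the Clifford algebra of $\R^{n+1}$, with $v^2=-|v|^2$ and with the standard monomials orthonormal. For $\Psi:M\to\Cl$ define
\[
D\Psi=\sum_i\tau_i\,\partial_{\tau_i}\Psi,\qquad J\Psi=\sum_k\be_k\otimes\be_k\Psi .
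\]
So $J\Psi$ is a vector field with coefficients in $\Cl$, and $v\cdot J\Psi=v\Psi$. Call $\Psi$ a \emph{harmonic spinor} when $D\Psi=0$. If $i\neq j$, then $\langle\tau_j\partial_i\Psi,\tau_i\partial_j\Psi\rangle=-\langle\tau_i\partial_i\Psi,\tau_j\partial_j\Psi\rangle$. The three terms of $q(Jd\Psi)$ are therefore $|d\Psi|^2$, $|D\Psi|^2$ and $|D\Psi|^2-2|d\Psi|^2$, so that
\begin{equation}\label{q3}
q(Jd\Psi)=2|D\Psi|^2-|d\Psi|^2 .
\end{equation}
It follows that on a complete stable $M$,
\begin{equation}\label{dirac}
\|d\Psi\|_2^2\le2\|D\Psi\|_2^2\qquad\text{for all }\Psi\in H^1 .
\end{equation}
Applied to $\chi\Psi$, this gives a Caccioppoli inequality for harmonic spinors.

The operator $D$ is symmetric because $M$ is minimal, and essentially self-adjoint because $M$ is complete \cite{Che}. By \eqref{dirac}, the domain of its closure is $H^1$. Suppose that $n\ge3$. For each bounded, compactly supported $f$, there is then an $\eta\in H^1$ with $D\eta=f$ and
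\begin{equation}\label{solve}
\|d\eta\|_2\le\sqrt2\|f\|_2,\qquad\|\eta\|_2\le C\|f\|_{\frac{2n}{n+2}},\qquad\|\eta\|_{\frac{2n}{n-1}}\le C\|f\|_{\frac{2n}{n+1}},
\end{equation}
where $C$ depends only on $n$. Indeed, \eqref{dirac} and the Michael--Simon inequality bound $(D-it)^{-1}:L^2\to L^{2n/(n-2)}$ uniformly for real $t\ne0$. Duality and interpolation give the second and third bounds for $(D-it)^{-1}f$, and $\eta$ is the real part of a weak limit as $t\to0$.

The first proposition concerns cones. Section 3 contains its proof.

\begin{prop}\label{cones}
Let $m\in\{2,3\}$ and let $\Sigma^m\to S^{m+1}$ be a closed, connected, one-sided minimal immersion. Then the cone over $\Sigma$ is unstable.
\end{prop}

From here through Section 6, assume that $3\le n\le6$ and that
\begin{equation}\label{hyp}
\parbox{0.8\textwidth}{\itshape if $2\le m\le n-1$, then a closed minimal immersion $\Sigma^m\to S^{m+1}$ with stable cone is totally geodesic.}
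\end{equation}
Simons \cite{Sim} proved this for two-sided $\Sigma$. In view of Proposition \ref{cones}, both theorems follow if \eqref{hyp} excludes complete, non-flat, stable minimal immersions $M^n\to\R^{n+1}$ with Euclidean volume growth.

Suppose to the contrary that these exist. Let $\Theta$ be the infimum of their densities at infinity, $\lim_{r\to\infty}\Vol(M\cap B_r)/\omega_nr^n$. The infimum is attained: by the usual choice of base points and scales, a minimizing sequence can be normalized so that $|A|(0)=1$ and $|A|\le2$ on balls that exhaust $\R^{n+1}$, and then it has a smooth limit. Fix a connected, non-flat $M$ with density $\Theta$, and note that $\Theta>1$.

\begin{lemma}\label{lim}
A sequence of translated and dilated copies of $M$ has a subsequence that either converges smoothly, or has curvature blowing up at some point. In the second case, the varifold limit $V$ is a cone of density $\Theta$ about each point of an affine subspace $S$ that contains all blow-up points, and one of the following holds:
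\begin{itemize}
\item[(a)] $S$ is a hyperplane and $V=\Theta[S]$.
\item[(b)] $\dim S\le n-2$ and $V$ is a sum of hyperplanes that contain $S$.
\item[(c)] $\dim S=n-1$ and $V$ is a sum of half-hyperplanes with boundary $S$.
\end{itemize}
The convergence is smooth off $S$.
\end{lemma}

\noindent\emph{Proof of Lemma \ref{lim}}: All mass ratios of $V$ are at most $\Theta$. Rescaling by the curvature near a blow-up point $z$ gives a complete, non-flat, stable limit whose density at infinity is at most the density of $V$ at $z$. The latter is therefore $\Theta$. By monotonicity, the points of density $\Theta$ form an affine subspace $S$, and $V$ is a cone about each of them and is invariant along $S$.

Off $S$, the sequence converges smoothly to a proper stable minimal immersion. The dilations about $S$ and the translations along $S$ lift to this immersion. If $\dim S\le n-2$, it is thus the product of $S$ with the cone over a closed minimal immersion $\Sigma^m\to S^{m+1}$, where $m=n-1-\dim S$. This cone is stable. So $\Sigma$ is totally geodesic, by \eqref{hyp} if $m\ge2$ and trivially if $m=1$. This is case (b). The other two values of $\dim S$ give (a) and (c). \qed

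\medskip
For $x\in\R^{n+1}$, let $\rho(x)$ be the supremum of the $r$ such that $|A|\le1/r$ on $M\cap B_r(x)$. This function is positive, finite and 1-Lipschitz. Let
\[
K=\{p\in M:\ |A|(p)\rho(p)\ge\tfrac12\}.
\]
Then
\begin{equation}\label{near}
\text{for each $x$ there is a $p\in K$ with $|p-x|\le2\rho(x)$.}
\end{equation}
To see this, choose $y\in M$ with $|y-x|\le\rho(x)$ and $|A|(y)\ge1/\rho(x)$. If $y\notin K$, then $\rho(y)<\rho(x)/2$, and the choice can be repeated from $y$. The process stops because $\rho$ is locally bounded below.

\begin{lemma}\label{bub}
If $p_j\in K$, then a subsequence of $\rho(p_j)^{-1}(M-p_j)$ converges smoothly to a connected, non-flat immersion. For each $L\ge1$ there is a $C$ such that the following hold when $p\in K$ and $s=\rho(p)$:
\begin{itemize}
\item[(i)] $C^{-1}s\le\rho\le Cs$ on $B_{Ls}(p)$.
\item[(ii)] $\inf_c\int_{B_{Ls}(p)}|\phi-c|^2\le Cs^2\int_{B_{Cs}(p)}|d\phi|^2$ for every function $\phi$.
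\item[(iii)] $\int_{B_s(p)}|\nabla h|^2\ge C^{-1}s^n$ for every affine function $h$ on $\R^{n+1}$ with unit gradient.
\end{itemize}
\end{lemma}

\noindent\emph{Proof of Lemma \ref{bub}}: The limit contains a smooth non-flat piece in $B_1$, so the second case of Lemma \ref{lim} does not occur. The component with this piece has density at least $\Theta$, so there is no other component. Items (i)--(iii) follow by compactness. \qed

\medskip
Call a sequence $M_j=r_j^{-1}(M-p_j)$ \emph{degenerate} if $p_j\in K$ and $r_j/\rho(p_j)\to\infty$. Its curvature blows up at the origin. By (i), the values of $\rho$ at the points of $K$ in any fixed ball tend uniformly to zero in the rescaled picture. Say that the sequence \emph{splits} if $\Theta$ is an integer $Q$ and each $M_j$ has a partition into sets $\Omega_j^1,\dots,\Omega_j^Q$ with two properties:
\begin{itemize}
\item The perimeter of $\Omega^a_j$ in any fixed ball tends to zero.
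\item $\Omega_j^a$ converges as a varifold to a hyperplane $P_a$ through the origin, with multiplicity one.
\end{itemize}
The hyperplanes need not be distinct.

\begin{prop}\label{sheets}
Every degenerate sequence has a subsequence that splits. In particular, $\Theta$ is an integer $Q\ge2$.
\end{prop}

\begin{prop}\label{toslab}
There are points $p_j\in K$ such that $\rho(p_j)^{-1}(M-p_j)$ converges smoothly to an immersion whose image lies between two parallel hyperplanes.
\end{prop}

\begin{prop}\label{slab}
A complete, connected, stable minimal immersion $M^n\to\R^{n+1}$ with Euclidean volume growth is flat if its image lies between two parallel hyperplanes.
\end{prop}

These are proved in Sections 4, 5 and 6. The limit in Proposition \ref{toslab} is stable, has Euclidean volume growth and is not flat. This contradicts Proposition \ref{slab}, and so proves Theorems \ref{main} and \ref{red}.

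\section{Proof of Proposition \ref{cones}}

The argument is in three parts.

\Part1 Suppose that the cone is stable. Separation of variables gives
\begin{equation}\label{link}
\QQ(f):=\int_\Sigma|df|^2-|A|^2|f|^2\ \ge\ -\frac{(m-1)^2}4\int_\Sigma|f|^2
\end{equation}
for twisted functions $f$ on $\Sigma$. These may take values in $\R^{m+2}$ or $\Lambda^2\R^{m+2}$. In this section $A$ and $\nabla$ refer to $\Sigma\to S^{m+1}$, the symbol $\Delta$ denotes the non-negative Hodge Laplacian, and $(\cdot,\cdot)$ and $\|\cdot\|$ are the $L^2$ product and norm. We identify 1-forms with tangent vector fields. Let $x$ be the position vector. Then
\[
\partial_X\nu=-AX,\qquad\partial_Xw=\nabla_Xw+\langle AX,w\rangle\nu-\langle X,w\rangle x,\qquad\mathrm{Ric}=(m-1)-A^2 .
\]
The Bochner formula, for ordinary or twisted 1-forms, reads
\begin{equation}\label{boch}
\|\nabla w\|^2=(\Delta w,w)+\|Aw\|^2-(m-1)\|w\|^2 .
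\end{equation}

Let $v$ be an ordinary 1-form and $w$ a twisted one. Then $\nu\wedge v$ and $x\wedge w$ are twisted, and
\begin{align*}
\partial_i(\nu\wedge v)&=-A\tau_i\wedge v+\nu\wedge\nabla_iv+\langle\tau_i,v\rangle\,x\wedge\nu,\\
\partial_i(x\wedge w)&=\tau_i\wedge w+x\wedge\nabla_iw+\langle A\tau_i,w\rangle\,x\wedge\nu .
\end{align*}
With $\tr A=0$ and \eqref{boch}, these give
\begin{equation}\label{wedge}
\QQ(\nu\wedge v)=(\Delta v,v)-(m-2)\|v\|^2,\qquad\QQ(\nu\wedge v,\,x\wedge w)=2(Av,w).
\end{equation}
Note also that $\nu\wedge v$ and $x\wedge w$ are pointwise orthogonal.

\Part2 Let $m=3$. Since $\Sigma$ is non-orientable, $b_3=0$. Its Euler characteristic is zero, so $b_1\ge1$. Let $v\neq0$ be a harmonic 1-form. By \eqref{wedge}, the section $\nu\wedge v$ gives equality in \eqref{link}. It therefore lies in the kernel of the non-negative form $\QQ+\|\cdot\|^2$. Pairing it with $x\wedge Av$ shows that $Av=0$. But then \eqref{boch} says that $\|\nabla v\|^2=-2\|v\|^2$, which is absurd.

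\Part3 Let $m=2$. A minimal sphere in $S^3$ is an equator \cite{Alm}, so $\Sigma$ is not $\mathbb{RP}^2$. Hence there is a twisted harmonic 1-form $w$ with $\|w\|=1$. Let $\alpha=Aw$, which is an ordinary 1-form. Since $|A|^2|w|^2=2|\alpha|^2$, formula \eqref{boch} gives
\[
\|\nabla w\|^2=\|\alpha\|^2-1,\qquad\QQ(w)=\QQ(x\wedge w)=0 .
\]
Let $\mathcal G=(\Delta+\frac14)^{-1}$. We apply \eqref{link} three times.

First take $f=x\wedge w-\nu\wedge v$. This gives $4(\alpha,v)\le\frac14+((\Delta+\frac14)v,v)$. The choice $v=2\mathcal G\alpha$ yields
\[
(\mathcal G\alpha,\alpha)\le\tfrac1{16}.
\]

Next take $f=w-u\nu$ with $u$ an ordinary function. One has $\QQ(u\nu)=\|du\|^2$. The Codazzi equation gives $\dv\alpha=\langle A,\nabla w\rangle$, and so
\[
\QQ(w,u\nu)=(\alpha,du)-\int u\langle A,\nabla w\rangle=2(\alpha,du).
\]
Thus $4(d^*\alpha,u)\le\frac14+((\Delta+\frac14)u,u)$, and $u=2\mathcal Gd^*\alpha$ yields
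\[
(\mathcal Gd^*\alpha,d^*\alpha)\le\tfrac1{16}.
\]

Finally, $*d\alpha$ is a twisted function, and the Codazzi equation gives $|d\alpha|\le|A||\nabla w|$. So for any twisted function $f$,
\[
2(f,*d\alpha)\le\int|A|^2f^2+\|\nabla w\|^2\le((\Delta+\tfrac14)f,f)+\|\alpha\|^2-1 .
\]
The choice $f=\mathcal G{*}d\alpha$ yields $(\mathcal Gd\alpha,d\alpha)\le\|\alpha\|^2-1$.

The operator $\mathcal G$ commutes with $d$ and $d^*$. Therefore
\[
\|\alpha\|^2=(\mathcal Gd\alpha,d\alpha)+(\mathcal Gd^*\alpha,d^*\alpha)+\tfrac14(\mathcal G\alpha,\alpha)\le\|\alpha\|^2-1+\tfrac1{16}+\tfrac1{64},
\]
which is a contradiction.

\section{Proof of Proposition \ref{sheets}}

There are six parts. The first five construct the sheets with unknown multiplicities, and the last shows that the multiplicities are one.

\Part1 Pass to a subsequence as in Lemma \ref{lim}. The origin lies in $S$. To avoid repeated extraction, take all limits in Parts 1--5 along a fixed free ultrafilter. Call a sequence $\phi=(\phi_j)$ of scalar or vector valued functions \emph{admissible} if it is bounded in $H^1(M_j)$.

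We claim that $V=\sum_Pm_P[P]$ is a sum over distinct hyperplanes, and that an admissible $\phi$ has a limit on each $P$ that is an $m_P$-valued $W^{1,2}$ map. With $\phi^i$ denoting the branches of this map, the meaning is that
\begin{equation}\label{conv}
\begin{aligned}
\int_{M_j}g(x,\phi_j)&\to\sum_P\int_P\sum_ig(x,\phi^i),\\
\int_{M_j}g(x,\phi_j)\nabla\phi_j&\to\sum_P\int_P\sum_ig(x,\phi^i)\nabla\phi^i
\end{aligned}
\end{equation}
for bounded continuous $g$ with compact support in $x$. The facts that we need about multi-valued maps are recalled in the Appendix.

In case (a) of Lemma \ref{lim}, the claim is Proposition A. In case (b), smooth convergence gives a limit on a covering space of each $P\setminus S$. It defines a $W^{1,2}$ map on $P$ because $S$ has zero capacity.

\Part2 Consider case (c). List the half-hyperplanes with repetition as $H_1,H_2,\dots$, and let $n_i$ be the inward unit conormal of $H_i$. An admissible sequence has a limit $\phi^i\in H^1(H_i)$ for each $i$, and \eqref{conv} holds with the $H_i$ in place of the hyperplanes. Passing to the limit in $\int\nabla(\psi\,g(\phi_j))=0$, with $\psi$ a test function on $\R^{n+1}$, gives
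\begin{equation}\label{bal}
\sum_ig(\phi^i)\,n_i=0\quad\text{almost everywhere on }S
\end{equation}
for $g\in C_c^1$.

Fix an admissible sequence. Enlarge it to a countable family by adding solutions of $D\eta=f$ as in \eqref{solve}. Here $f$ runs over a countable subset of $C_c^\infty$ of the disjoint union of the open $H_i$ that is dense in $L^2\cap L^{2n/(n+2)}$, and $f$ is moved to $M_j$ by the smooth convergence. For almost every $t\in S$, call two indices equivalent if the corresponding traces agree at $t$ for every member of the family. By \eqref{bal}, the vectors $n_i$ in each class sum to zero. It suffices to show that almost everywhere no class has more than two elements. Each class is then a pair of opposite half-hyperplanes. So $V$ is a sum of hyperplanes, and on each hyperplane the unordered traces from the two sides of $S$ agree. This gives the claim of Part 1.

Suppose that $1,2,3$ are equivalent on a set of positive measure. By density and weak compactness, for all bounded, compactly supported $f_i$ on $H_i$, $i\le3$, there are $\eta^i\in H^1(H_i)$ with $D\eta^i=f_i$ whose traces agree on this set. They obey the first two bounds in \eqref{solve}. Those bounds are scale invariant. By dilating about a density point and taking weak limits, we find such solutions with a common trace $v$ on all of $S$.

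Take $f_i=D\psi_i$, with $\psi_i$ smooth and compactly supported up to the boundary. Then $\eta^i-\psi_i$ is a harmonic spinor in $H^1(H_i)$. Its Fourier transform along $S$ solves $\partial_s\hat u=\sqrt{-1}\,n_i\xi\,\hat u$, where $s$ is the distance to $S$. The Hermitian operator $\sqrt{-1}\,n_i\xi$ on $\Cl_\C$ has square $|\xi|^2$ and anticommutes with $n_i$. So its negative eigenspace $W_i(\xi)$ has half the dimension of $\Cl_\C$. Square integrability requires
\[
\hat v(\xi)-\hat\psi_i(0,\xi)\in W_i(\xi)\qquad\text{for }i=1,2,3 .
\]
As the $\psi_i$ are arbitrary, the map $\Cl_\C\to\bigoplus_{i\le3}\Cl_\C/W_i(\xi)$ is onto for almost every $\xi$. This is impossible by dimension.

\Part3 On sequences that are bounded in $L^2(M_j;\C)$, use the product
\[
\langle f,f'\rangle=\lim_{R\to\infty}\lim_j\int_{B_R}f_j\bar f_j'
\]
and divide by the null sequences. The result is a Hilbert space. It is isometric to the closed subspace of the ultraproduct that is generated by the sequences with uniformly bounded support. Let $\HH^1$ be the set of classes of admissible sequences, and let $\HH$ be its closure.

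If $\phi$ is admissible, then so is $g(x,\phi_j)$ for compactly supported Lipschitz $g$. By \eqref{conv}, every function of $(x,\phi^i)$ that is square integrable for the measure $\sum_P\int_P\sum_i$ thus defines an element of $\HH$ with the same norm. The Sobolev inequality shows that the function $\phi^i$ defines $\phi$ itself. In particular, bounded functions of $x$ act on $\HH$, and $\HH=\bigoplus_P\HH_P$. Equal branches have equal differentials almost everywhere, so $\nabla\phi^i$ defines an element $\nabla\phi\in\HH\otimes\R^{n+1}$. By \eqref{conv}, applied to pairs of admissible sequences, this is the orthogonal projection of the class of $(\nabla\phi_j)$.

Let $\partial_k$ denote the derivatives in orthonormal coordinates on $P$. The identities (A.1) of the Appendix say that for $\phi,\psi\in\HH^1$,
\begin{equation}\label{ibp}
\langle\partial_k\phi,\psi\rangle_P=-\langle\phi,\partial_k\psi\rangle_P,\qquad\langle\partial_k\phi,\partial_l\psi\rangle_P=\langle\partial_l\phi,\partial_k\psi\rangle_P .
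\end{equation}
Use $\nabla$ to define $D$ on $\HH^1\otimes\Cl$. By \eqref{ibp}, it is symmetric, and
\begin{equation}\label{norm}
\|(D\pm i)\phi\|_P^2=\|\nabla\phi\|_P^2+\|\phi\|_P^2 .
\end{equation}
If $f\in\HH\otimes\Cl$, then $\phi_j=(D\pm i)^{-1}f_j$ is admissible by \eqref{dirac}, and $(D\pm i)\phi=f$. So \emph{$D$ is self-adjoint with domain $\HH^1\otimes\Cl$}. This is where stability enters; the assertion would be false on a branched cover of $P$. By \eqref{norm}, the resolvents preserve each $\HH_P\otimes\Cl$.

\Part4 Fix $P$ and work in $\HH_P\otimes\Cl$. For $\phi$ and $\psi$ in the domain of $D$, the identities \eqref{ibp} give
\[
\langle\partial_k\phi,(D+i)\psi\rangle=-\langle(D-i)\phi,\partial_k\psi\rangle .
\]
Hence $\partial_k(D-i)^{-1}f=(D-i)^{-1}\partial_kf$ for $f$ in the domain. The bounded operator $\partial_k(D-i)^{-1}$ therefore commutes with $(D-i)^{-1}$, and so with the spectral projections of $D$. On each spectral subspace $\{|D|\le\lambda\}$, the $\partial_k$ are bounded and skew-adjoint, and they commute by \eqref{ibp}. It follows that their closures generate a unitary representation of $\R^n$ on $\HH_P$. By \eqref{norm}, the common domain of the generators is $\HH^1\cap\HH_P$.

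Multiplication by $e^{i\xi\cdot x}$ preserves this domain and conjugates $\partial_k$ to $\partial_k+i\xi_k$. These are the Weyl relations. The Stone--von Neumann theorem \cite{Fo} now gives a Hilbert space $\mathcal E_P$ and an isometry
\[
\HH_P\cong L^2(P)\otimes\mathcal E_P
\]
under which $\partial_k$ and the functions of $x$ act in the standard way on the first factor.

\Part5 Let $\Gamma=e^{-|x|^2}$. If $z\in\mathcal E_P$, then $\Gamma\otimes z$ lies in $\HH^1$. Let $\phi$ be any finite tuple of such elements. The branches of $\Gamma^{-1}\phi$ have zero differential, so this $m_P$-valued map is constant. It follows that $\dim\mathcal E_P\le m_P$.

Now form $\phi$ from bases of all the $\mathcal E_P$. Let $z_b$ denote the distinct values of $\Gamma^{-1}\phi$ on the various hyperplanes, with $P_b$ the corresponding hyperplane and $m_b$ the multiplicity. Every element of $\HH$ is a combination of the components of $\phi$ with coefficients depending only on $x$. So the $z_b$ are non-zero, those on different hyperplanes are distinct, and
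\begin{equation}\label{single}
\parbox{0.8\textwidth}{\itshape the limit of any admissible sequence consists of one single valued $H^1$ function on $P_b$ for each $b$, counted $m_b$ times.}
\end{equation}

Fix a small $\delta>0$. In any fixed ball, the volume of the set where $\delta\le|\Gamma^{-1}\phi_j-z_b|\le2\delta$ tends to zero. By the coarea formula and the $H^1$ bound, there are a subsequence and $t_j\in(\delta,2\delta)$ such that the sets
\[
\Omega_j^b=\{|\Gamma^{-1}\phi_j-z_b|<t_j\}
\]
have perimeters that tend locally to zero. They converge as varifolds to $m_b[P_b]$. Add the remainder of $M_j$ to one of them. Thus $\Theta=\sum m_b$ is an integer $Q$, and a subsequence splits if all $m_b=1$.

This is so if each hyperplane has a point near which the convergence is smooth. In that event, bump functions on the local sheets separate all branches, and \eqref{single} applies. In particular, the proposition holds in cases (b) and (c).

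\Part6 Case (a) is treated by continuity in the scale. First note the following about a sequence that splits. Let $\psi\in C_c^\infty(\R^{n+1})$ and $c_1,\dots,c_Q\in\Cl$, and use \eqref{solve} to solve
\begin{equation}\label{model}
D\eta_j=\sum_a1_{\Omega_j^a}(D\psi)\,c_a .
\end{equation}
By Proposition A, the limit of $\eta_j$ on the $a$-th sheet is an $H^1$ solution of $D\eta=(D\psi)c_a$ on $P_a$. It is therefore $\psi c_a$.

Let $p\in K$. Call $(p,r)$ \emph{resolved} if $r^{-1}(M-p)$ carries a real function $\phi$ with
\[
\int_{B_1}|\nabla\phi|^2\le C_0,\qquad\Vol\big(B_1\cap\{|\phi-a|<\tfrac14\}\big)>\omega_n-\epsilon_0\quad\text{for }a=1,\dots,Q .
\]
Take $c_a=a$ and $\psi=1$ on $B_1$ in \eqref{model}. This shows that, for a suitable $C_0=C_0(n,Q)$ and any $\epsilon_0>0$, the terms of a sequence that splits are eventually resolved.

Conversely, if $\epsilon_0$ is small, then a degenerate sequence with resolved terms has a subsequence that splits. Indeed, after truncation and localization, \eqref{single} applies to the functions $\phi$. Each resulting function on a unit disc has energy at most $C_0$, and is within $\frac14$ of $\{1,\dots,Q\}$ off a set of measure $Q\epsilon_0$. An $H^1$ function cannot jump, so by compactness each is within $\frac13$ of a single integer on three quarters of its disc. If some $m_b$ were at least 2, the mass of $V$ in $B_1$ would be at least $\frac32\omega_n+(Q-1)(\omega_n-\epsilon_0)$, which exceeds $Q\omega_n$.

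Suppose now that $M_j=r_j^{-1}(M-p_j)$ converges to $Q[P]$ and that no subsequence splits. Fix $L$. In the rescaled picture, the balls $B_{L\rho(p)}(p)$ with $p\in K$ that meet $B_1$ have radii tending to zero. By the Vitali lemma and Lemma \ref{bub}(iii), they cover a volume of at most $C(L)\int_{B_2}|\nabla h|^2$, where $h$ is the height over $P$. This tends to zero. So there are $L_j\to\infty$ and $x_j\in M\cap B_{r_j}(p_j)$ that lie in no ball $B_{L_j\rho(p)}(p)$ with $p\in K$.

Choose $p_j'\in K$ for $x_j$ by \eqref{near}. Then $\rho(x_j)/\rho(p_j')\to\infty$, and $\rho(x_j)\le2r_j$. The sequence given by $(p_j',\rho(x_j))$ is degenerate, and it converges smoothly near the limit of $x_j$. By Part 5, we may pass to a subsequence along which it is resolved. On the other hand, for large $j$ no pair $(p'_j,r)$ with $4r_j\le r\le8r_j$ is resolved, because splitting is unaffected by bounded translations and dilations. So there are $t_j\ge\rho(x_j)$ with $(p_j',t_j)$ resolved and $(p_j',2t_j)$ not resolved. The first of these sequences has a subsequence that splits. The second then splits too, and so is eventually resolved. This contradiction ends the proof.

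\section{Proof of Proposition \ref{toslab}}

This proof also has six parts. Throughout it,
\[
\gamma=\frac1{n+1},\qquad\kappa=n-2+2\gamma=n-\frac{2n}{n+1},\qquad\|\Psi\|_{p,r}^2=r^{-n}\int_{B_r(p)}|\Psi|^2 .
\]
Let $K'\subset K$ be maximal subject to the balls $B_{\rho(p)/4}(p)$ being disjoint. It can be chosen to contain any given point of $K$. By Lemma \ref{bub}(i), the balls $B_{L\rho(p)}(p)$ with $p\in K'$ have overlap bounded in terms of $L$, and they cover $K$ when $L$ is large.

The compactness arguments below rest on one remark. Suppose that a sequence splits, and that $\Psi_j$ are harmonic spinors bounded in $L^2(B_1)$. By the Caccioppoli and Sobolev inequalities and Proposition A, a subsequence converges on each sheet to a harmonic function on $P_a\cap B_1$, with convergence of $L^2$ norms on smaller balls.

\Part1 Put $\osc_p(r)=\inf_{c\in\Cl}\|\Psi-c\|_{p,r}$.

\begin{lemma}\label{three}
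There are $L_1$ and $c>0$ with the following property. Let $p\in K$ and $r\ge L_1\rho(p)$, and let $\Psi$ be a harmonic spinor on $B_r(p)$ with $\osc_p(r)\le2^\gamma\osc_p(r/2)$. Then
\[
\int_{B_{L_1\rho(p)}(p)}|d\Psi|^2\ge c\,\rho(p)^\kappa r^{-2\gamma}\osc_p(r)^2 .
\]
\end{lemma}

\noindent\emph{Proof of Lemma \ref{three}}: This is a three circles argument. We claim that the hypothesis implies $\osc_p(r/2)\le2^\gamma\osc_p(r/4)$ when $r/\rho(p)$ is large. If not, normalize so that $r=1$ and $\osc_p(1/2)=1$, and pass to a limit using Proposition \ref{sheets}. The limit consists of harmonic functions on $Q$ discs, so $\osc(t)^2=\sum_{k\ge0}\alpha_kt^{2k}$ with $\alpha_k\ge0$. It has $4^{-\gamma}\osc(1)^2+4^\gamma\osc(1/4)^2\le2\osc(1/2)^2$, which is to say that
\[
\sum_k\alpha_k4^{-k}\big(4^{k-\gamma}+4^{\gamma-k}-2\big)\le0 .
\]
Since $\gamma$ is not an integer, all $\alpha_k$ vanish. This contradicts the normalization.

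Iterate the claim down to a fixed multiple $t$ of $\rho(p)$. This gives $\osc_p(t)\ge(t/r)^\gamma\osc_p(r)$. Now apply Lemma \ref{bub}(ii). \qed

\medskip
A first consequence is the packing bound
\begin{equation}\label{pack}
\sum_{p'\in K'\cap B_r(p)}\rho(p')^\kappa\le Cr^\kappa\qquad\text{for }p\in K,\ r\ge\rho(p).
\end{equation}
By Lemma \ref{bub}(i), a sequence of counterexamples would be degenerate, and we may assume that it splits. Solve \eqref{model} with $\psi=1$ on $B_4$ and $(c_a)=(1,0,\dots,0)$. The solutions are harmonic spinors on $B_4$ with bounded energy. The points $p'\in K\cap B_1$ accumulate only on $S$, which lies in every $P_a$. So $\osc_{p'}(1)$ and $\osc_{p'}(1/2)$ tend uniformly to the same number, and this number is positive because $Q\ge2$. Summing Lemma \ref{three} over $K'\cap B_1$ gives \eqref{pack}.

\Part2 Let $\Lambda$ be large. There is a $p\in K$ such that $\rho\le2\rho(p)$ on $K\cap B_{\Lambda\rho(p)}(p)$. Otherwise there would be a sequence in $K$ with $\rho(p_{k+1})>2\rho(p_k)$ and $|p_{k+1}-p_k|\le\Lambda\rho(p_k)$. Then $|p_k-p_0|\le\Lambda\rho(p_k)$ and $\rho(p_k)\to\infty$, contrary to Lemma \ref{bub}(i). Translate and dilate $M$ so that
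\[
0\in K',\qquad\rho(0)=1,\qquad\rho\le2\ \text{ on }K\cap B_\Lambda .
\]
These are the rescalings that appear in Proposition \ref{toslab}. All constants below are independent of $\Lambda$.

The goal of this part is to label the sheets so that the labels change only near $K$. We do this by minimizing perimeter.

\begin{lemma}\label{cut}
There is an $\epsilon>0$ such that for each $\delta>0$ there is an $L$ with the following property. Let $p\in K$, $|x-p|\le2r$ and $r\ge L\rho(p)$. If $\Omega\subset M$ minimizes perimeter in $B_r(x)$ and $\Per(\Omega;B_r(x))\le\epsilon r^{n-1}$, then $\Per(\Omega;B_{r/2}(x))\le\delta(r/2)^{n-1}$.
\end{lemma}

\noindent\emph{Proof of Lemma \ref{cut}}: Take a sequence of counterexamples with $r=1$ and $L\to\infty$, and assume that it splits. By Proposition A, on each sheet $\Omega$ converges to a subset of the disc $P_a\cap B_1(x)$ with perimeter at most $\epsilon$. Let $\hat\Omega$ be the union of the sheets on which this subset is more than half of the disc. Let $v(t)$ be the volume in $B_t(x)$ of the symmetric difference of $\Omega$ and $\hat\Omega$. The relative isoperimetric inequality on the discs gives $v(0.9)\le C\epsilon^{n/(n-1)}+o(1)$. For almost every $t<1$, comparison with $\hat\Omega$ and the Michael--Simon inequality give
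\[
\Per(\Omega;B_t(x))\le v'(t)+o(1),\qquad v(t)^{(n-1)/n}\le Cv'(t)+o(1).
\]
If $\epsilon$ is small, the second inequality forces $v(0.6)\to0$. The first then gives $\Per(\Omega;B_{1/2}(x))\to0$. \qed

\medskip
By Proposition \ref{sheets}, $M\cap B_\Lambda$ has a partition into $Q$ sheets with perimeters $o(\Lambda^{n-1})$. Replace each sheet by a set that minimizes perimeter among those that agree with it outside $\bar B_{\Lambda/2}$. By the Michael--Simon inequality, this changes it by a set of volume $o(\Lambda^n)$.

Let $x\in M\cap B_{\Lambda/10}$, and choose $p\in K$ by \eqref{near}. Suppose that $\rho(x)\ge L\rho(p)$. Then Lemma \ref{cut}, with $\delta\le\epsilon$, can be iterated from the radius $\Lambda/4$ to a radius between $\rho(x)/2$ and $\rho(x)$. At that scale $M$ has bounded geometry. If $\delta$ is small, the lower density bound for perimeter minimizers shows that $x$ is on the boundary of none of the minimizers. Their boundaries in $B_{\Lambda/10}$ thus lie in the balls $B_{2L\rho(p)}(p)$ with $p\in K$.

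Make the minimizers into a partition by removing from each the preceding ones, and adding what is left of $M$ to the last. Smooth the characteristic functions using a partition of unity by intrinsic balls of radius $\rho/10$. The result is a set of functions $U_1,\dots,U_Q\ge0$ with sum 1 and $|\nabla U_a|\le C/\rho$. In $B_{\Lambda/20}$, they are locally constant with values in $\{0,1\}$ off the set
\[
Z=\bigcup_{p\in K'\cap B_\Lambda}B_{L_2\rho(p)}(p),
\]
for a suitable constant $L_2$. Define
\[
N(R)=\sum_{p\in K'\cap B_R}\rho(p)^\kappa\ \ge1 .
\]

Say that a radius $R$ is \emph{in range} if $R_1\le R\le c_1\Lambda$. The constant $R_1$ will be increased, and $c_1$ decreased, finitely many times. Let $r$ and $R$ be in range, $p\in K\cap B_{c_1\Lambda}$ and $0\le t\le\frac{2n}{n+1}$. Since $\rho\le2$ on $K\cap B_\Lambda$ and $n-t\ge\kappa$, we have
\begin{equation}\label{holes}
\int_{Z\cap B_{3R/4}}\rho^{-t}\le CN(R),\qquad\int_{Z\cap B_r(p)}\rho^{-t}\le Cr^\kappa ,
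\end{equation}
the second by \eqref{pack}.

The $U_a$ label the sheets at every large scale:
\begin{equation}\label{label}
\parbox{0.8\textwidth}{\itshape Suppose that a sequence of such pairs $(p,r)$ with $r\to\infty$ splits. Then, after passing to a subsequence and renumbering, $U_a-1_{\Omega^a_j}\to0$ in $L^1$ of the rescaled unit ball.}
\end{equation}
Indeed, $\kappa<n-1$. So \eqref{holes} and Proposition A show that each $U_a$ converges on each sheet to the constant 0 or 1. Hence $(\omega_nr^n)^{-1}\int_{B_r(p)}U_a$ is within $\frac14$ of an integer for all $r$ in range. This quantity is continuous in $r$. It is near 1 when $r=c_1\Lambda$ and $\Lambda$ is large, by construction. So the integer is always 1, which gives \eqref{label}.

\Part3 For $c=(c_1,\dots,c_Q)\in\Cl^Q$, write $Uc=\sum U_ac_a$.

\begin{lemma}\label{energy}
Let $R$ and $8R$ be in range, and let $G=\max|c_a-c_b|$. Let $\eta$ be the solution from \eqref{solve} of $D\eta=1_{B_{4R}}D(Uc)$, so that $\Psi=Uc-\eta$ is a harmonic spinor on $B_{4R}$. Then
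\begin{gather}
\int|\eta|^2\le CG^2N(8R)^{1+2/n},\qquad\int_{B_{4R}}|\eta||\nabla U_a|\le CGN(8R)^{1+1/n},\label{eta}\\
\int_{B_{2R}}|d\Psi|^2\ge C^{-1}G^2N(R).\label{gain}
\end{gather}
\end{lemma}

\noindent\emph{Proof of Lemma \ref{energy}}: The bounds \eqref{eta} follow from \eqref{solve}, \eqref{holes} and H\"older's inequality. For \eqref{gain}, subtract a constant so that $c_1=0$. Then $|c|$ is comparable to $G$. Fix $p\in K'\cap B_R$. We use two facts about radii $r$ in range.

First, for any $c'\in\Cl^Q$ there is a harmonic spinor on $B_r(p)$ that is within $Cr^{-\gamma}|c'|$ of $Uc'$ in the norm $\|\cdot\|_{p,r}$. This follows from \eqref{solve} and \eqref{holes}, since $\kappa(1+2/n)-n=-2\gamma$. For the same reason, $\|\Psi-Uc\|_{p,R}\le CR^{-\gamma}|c|$.

Second, there is a $\theta\in(0,1)$ such that each harmonic spinor $\Phi$ on $B_r(p)$ has a $c'$ with
\[
|c'|\le C\|\Phi\|_{p,r},\qquad\|\Phi-Uc'\|_{p,\theta r}\le\tfrac12\|\Phi\|_{p,r}.
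\]
This follows from \eqref{label} by compactness, with $c'_a$ the value at the origin of the limit on the $a$-th sheet.

Let $r_k=\theta^kR$ and $c^0=c$. Given $c^k$, put $\sigma_k=\|\Psi-Uc^k\|_{p,r_k}$. Subtract from $\Psi$ the harmonic spinor that the first fact gives for $c^k$, and apply the second fact to the difference. This produces $c^{k+1}$ with
\[
\sigma_{k+1}\le\tfrac12\sigma_k+Cr_k^{-\gamma}|c^k|,\qquad|c^{k+1}-c^k|\le C\big(\sigma_k+r_k^{-\gamma}|c^k|\big).
\]
The numbers $r_k^{-\gamma}$ increase geometrically. So induction gives $\sigma_k+|c^k-c|\le Cr_k^{-\gamma}|c|$ for as long as $r_k$ exceeds a large constant.

Stop when $r_k$ is comparable to a large fixed constant. At the radii $r_k$ and $r_k/2$, the spinor $\Psi$ then differs from $Uc$ by a small multiple of $G$. By \eqref{label}, $\osc_p(r_k)$ is comparable to $G$ and is at most $2^\gamma\osc_p(r_k/2)$. Lemma \ref{three} bounds the energy of $\Psi$ in $B_{L_1\rho(p)}(p)$ from below by $C^{-1}G^2\rho(p)^\kappa$. Summing over $p$ gives \eqref{gain}. \qed

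\medskip
Take $c=(0,1,\dots,1)$ and compare \eqref{gain} with the Caccioppoli inequality. This shows that
\begin{equation}\label{Nbound}
N(R)\le CR^{n-2}\qquad\text{for $R$ in range.}
\end{equation}

\Part4 This part compares the sheets with hyperplanes by the excess decay method of De Giorgi and Allard (see \cite{Si}). With $h$ and $h_a$ running over affine functions on $\R^{n+1}$ with unit gradient, define
\[
W(R)=\min_h\sup_{M\cap B_R}|h|,\qquad E(R)=\min_{h_1,\dots,h_Q}R^{-n}\sum_a\int_{B_R}U_ah_a^2 .
\]
Then $E\le CW^2$ and $C^{-1}\le W(R)\le R$. The lower bound comes from Lemma \ref{bub}(iii).

Let $h$ and $h_a$ be minimizers, and let $n_a$ be the gradient of $h_a$. With a suitable choice of signs,
\begin{equation}\label{planes}
|h_a-h|\le CW(R)\quad\text{on the Euclidean ball }B_R .
\end{equation}
To see this, write $h=\lambda h_a+\ell$, with $|\lambda|\le1$ and the gradient of $\ell$ orthogonal to $n_a$. By \eqref{label}, the hyperplane $\{h_a=0\}$ is close at the scale $R$ to the $a$-th sheet. So $\sup_{B_R}\ell^2\le CR^{-n}\int_{B_R}U_a\ell^2\le CW^2$. Then $1-\lambda^2\le CW^2/R^2$, and \eqref{planes} follows.

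The function $h_a$ is harmonic on $M$. Multiply its equation by $\chi^2U_ah_a$, with $\chi$ a cut-off function, and use \eqref{holes} and \eqref{planes}. The result is
\begin{equation}\label{tilt}
\sum_a\int_{B_{R/2}}U_a|\nabla h_a|^2\le C\big(R^{n-2}E(R)+W(R)N(R)\big).
\end{equation}

\begin{lemma}\label{decay}
There is a $\theta\in(0,1)$ such that for $R$ in range,
\[
E(\theta R)\le\theta^3E(R)+CR^{2-n}W(R)N(R).
\]
\end{lemma}

\noindent\emph{Proof of Lemma \ref{decay}}: Fix a small $\theta$ and suppose that this fails along a sequence with $R\to\infty$ and $C\to\infty$. Since $E(\theta R)\le\theta^{-n}E(R)$, the number $\beta=R^{2-n}WN/E$, evaluated at $R$, tends to zero. Let $u=h_a/\sqrt E$, regarded as a function on the rescaled unit ball. By \eqref{tilt}, $\int_{B_{1/2}}U_a(u^2+|\nabla u|^2)$ is bounded. By \eqref{holes}, \eqref{planes} and \eqref{Nbound},
\begin{gather*}
\int_{B_{1/2}}|\nabla U_a|(1+u^2)\le CR^{1-n}NW^2/E\le C\beta,\\
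\int_{B_{1/2}}|\nabla U_a||\nabla u|\le CR^{2-n}N/\sqrt E\le C\sqrt\beta .
\end{gather*}
So $U_au$ and $U_au^2$ are bounded in $W^{1,1}(B_{1/2})$. The latter is locally equi-integrable by the Michael--Simon inequality. By Proposition A and \eqref{label}, $U_au$ converges to a function $u_\infty$ on $P_a$, and to zero on the other sheets. For a test function $\psi$ on $B_{1/2}$,
\[
\int U_au\,\Delta\psi=\int\psi\,\nabla U_a\cdot\nabla u-\int u\,\nabla U_a\cdot\nabla\psi\to0 .
\]
Thus $u_\infty$ is harmonic, with bounded $L^2$ norm.

Subtract from $h_a$ the first order Taylor polynomial of $u_\infty$, multiplied by $\sqrt E$, scaled back, and extended so as to be constant along $n_a$. The new function has a gradient of norm at least 1, so normalizing it does not increase its size. Doing this for each $a$ gives $E(\theta R)\le(C\theta^4+o(1))E(R)$, with $C$ independent of $\theta$. This is a contradiction when $\theta$ is small. \qed

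\Part5 We now test stability with the sum of a dilation and a harmonic spinor. Let $R$ and $8R$ be in range. In this part $h_a$ and $n_a$ belong to $E(8R)$, and $E$, $W$, $N$ without an argument are evaluated at $8R$. There are three steps.

\Step1 For $x_0\in\bar B_R$, let $c_a=-h_a(x_0)n_a$. This is the vector from $x_0$ to the nearest point of $\{h_a=0\}$, and we view it in $\Cl$. Choose $x_0$ to maximize $G=\max|c_a-c_b|$. Let $\pi_a$ be the orthogonal projection onto $n_a^\perp$. Then
\[
|c_a|\le CR,\qquad|\pi_a-\pi_b|\le2G/R,\qquad G\le CW ,
\]
the last by \eqref{planes}. Moreover $\big||h_a|-|h_b|\big|\le G$ on $B_R$. The mean value inequality for $h_1^2$ therefore gives
\begin{equation}\label{width}
W(R/2)^2\le C(G^2+E).
\end{equation}

Let $\Psi$ and $\eta$ be given by Lemma \ref{energy}. Define
\begin{gather*}
Y=(x-x_0)\otimes1+J\Psi,\qquad Y_a=(x-x_0)\otimes1+Jc_a,\\
t_a=|\nabla h_a|+|h_a|/R,\qquad\zeta=|\eta|+G1_Z .
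\end{gather*}
Observe that $n_a\cdot Y_a=h_a$, and that $\nu$ is within $2|\nabla h_a|$ of $\pm n_a$. Where $U_a\ne0$ in $B_{4R}$, we thus have $|\Psi-c_a|\le\zeta$ and $|\nu\cdot Y|\le CRt_a+\zeta$. Put
\[
\mathfrak e=\int_{B_{4R}}\Big(\sum_aU_at_a^2+R^{-2}\zeta^2\Big).
\]
By \eqref{tilt}, \eqref{eta}, \eqref{holes} and \eqref{Nbound},
\begin{equation}\label{err}
\mathfrak e\le C\big(R^{n-2}E+WN+R^{-4/n}G^2N\big).
\end{equation}

\Step2 Let $\chi$ be a standard cut-off function on $\R^{n+1}$, equal to 1 on $B_{2R}$ and supported in $B_{3R}$. Since $dY=I+Jd\Psi$, formulas \eqref{q1}--\eqref{q3} give
\[
\int\chi^2|d\Psi|^2\le\int|\nabla\chi|^2|\nu\cdot Y|^2+\int q\big(Jd\Psi,\ \chi^2I+Y\otimes d\chi^2\big).
\]
Let $\mathsf B_a$ be the differential on $\R^{n+1}$ of $\chi^2Y_a$. It obeys $|\mathsf B_a|\le C\chi$. Where $U_a\neq0$, its restriction to $TM$ differs from $\chi^2I+Y\otimes d\chi^2$ by at most $C\chi\zeta/R$. Hence
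\begin{equation}\label{test}
\int\chi^2|d\Psi|^2\le C\mathfrak e+C\mathfrak e^{1/2}\|\chi\,d\Psi\|_2+\sum_a\int U_a\,q(Jd\Psi,\mathsf B_a).
\end{equation}

\Step3 Up to small errors, the last integrand is a divergence on each sheet. Let $\pi$ be the projection onto $T_xM$. By the definition of $q$,
\[
q(Jd\Psi,\mathsf B_a)=\sum_i\langle\nu\,\partial_i\Psi,\nu\cdot\mathsf B_a\tau_i\rangle+\sum_l\big\langle\nabla(\be_l\Psi),\ \tr(\pi\mathsf B_a)\pi\be_l-\mathsf B_a\pi\be_l\big\rangle .
\]
Since $n_a\cdot\chi^2Y_a=\chi^2h_a$, the first sum is at most $C\chi t_a|d\Psi|$. Replacing $\pi$ by $\pi_a$ in the second sum makes an error of the same size. It remains to estimate
\[
\sum_{a,l}\int U_a\langle\nabla(\be_l\Psi),F^a_l\rangle,\qquad\text{where }F_l^a=\tr(\pi_a\mathsf B_a)\pi_a\be_l-\mathsf B_a\pi_a\be_l .
\]

The divergence of $F_l^a$ along $n_a^\perp$ vanishes identically, because partial derivatives commute. So its divergence along $M$ is at most $Ct_a/R$. Also $|F_l^a|\le C$ and $|F_l^a-F_l^b|\le CG/R$. Integrate by parts, with $\Psi-c_a$ in place of $\Psi$ in the $a$-th term. The terms that contain $\dv F^a_l$ are at most $C\mathfrak e$. The others are
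\[
-\sum_{a,l}\int\big\langle\be_l(\Psi-c_a),\ \nabla U_a\cdot F_l^a\big\rangle .
\]
Now $\Psi-c_a=-\eta+O(G)$ and $\sum_a\nabla U_a=0$. So this sum is at most
\[
C\sum_a\int_{B_{3R}}\big(G+GR^{-1}|\eta|\big)|\nabla U_a|\le CWN+CR^{-2/n}G^2N,
\]
by \eqref{holes}, \eqref{eta} and \eqref{Nbound}. Insert these bounds in \eqref{test}, absorb $\|\chi\,d\Psi\|_2$, and use \eqref{gain} and \eqref{err}. The conclusion is that
\begin{equation}\label{key}
G^2N(R)\le C\big(R^{n-2}E(8R)+W(8R)N(8R)\big)+CR^{-2/n}G^2N(8R).
\end{equation}

\Part6 The product $\mathsf F=WN$ is non-decreasing, and $C^{-1}\le\mathsf F(R)\le CR^{n-1}$. Fix a large $R_0$. Choose $R_*\in[R_0,c_1\Lambda]$ so that
\begin{equation}\label{good}
\mathsf F(R)\le2(R/R_*)^{n-1/2}\,\mathsf F(R_*)\qquad\text{for all }R\in[R_0,c_1\Lambda].
\end{equation}
The case $R=R_0$ bounds $R_*$ in terms of $R_0$, independently of $\Lambda$. Since $W$ and $N$ are each non-decreasing, \eqref{good} gives $W(16R_*)\le CW(R_*)$ and $N(16R_*)\le CN(R_*)$.

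Iterate Lemma \ref{decay} from a radius comparable to $\Lambda$ down to $16R_*$. By \eqref{good}, the error terms are dominated by a geometric series with ratio $\theta^{3/2}$. The initial term contributes at most $CR_*^3/\Lambda$. So when $\Lambda$ is large in terms of $R_0$,
\[
E(16R_*)\le CR_*^{2-n}W(R_*)N(R_*)\le CW(R_*).
\]
Apply \eqref{key} with $R=2R_*$. If $R_0$ is large, its last term is absorbed, and it gives $G^2\le CW(R_*)$. Then \eqref{width} gives $W(R_*)^2\le CW(R_*)$.

We have shown that $W(R_0)\le C$ for all sufficiently large $\Lambda$, with $C$ independent of $R_0$. Let $\Lambda\to\infty$ along a sequence for which the rescalings converge, as in Lemma \ref{bub}. The part of the limit in any ball is within distance $C$ of a hyperplane. So the whole limit is within distance $C$ of a hyperplane.

\section{Proof of Proposition \ref{slab}}

Let $e$ be a unit vector such that $h=x\cdot e$ is bounded on $M$. Write
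\[
y=x-he,\qquad r=|y|,\qquad T=|\nabla h|^2=1-(\nu\cdot e)^2,\qquad\sigma=(\nu\cdot y)^2/r^2\le T .
\]
Fix $\delta\in(0,1)$, and let $s=n-2+\delta\le5$ and $\varphi=(1+r^2)^{-s/2}$. The two parts below show that $T=0$.

\Part1 The function $h$ is bounded and harmonic, so $\int_{B_R}T\le CR^{n-2}$. Let $\psi=(1+|x|^2)^{-s/2}$, which is comparable to $\varphi$ on $M$. Since $\Delta|x|^2=2n$, we have $\Delta\psi\le s\delta(1+|x|^2)^{-(n+\delta)/2}$. Since also $\Delta h^2=2T$, the volume growth gives
\begin{equation}\label{finite}
\int\varphi T\le C\int h^2\Delta\psi\le C\delta\int(1+|x|^2)^{-(n+\delta)/2}\le C,
\end{equation}
with $C$ independent of $\delta$.

\Part2 Use the vector field $\sqrt\varphi\,y$ in \eqref{q1}. Let $a=-r\varphi'/\varphi$, which takes values in $[0,s]$. The field $X=\varphi y$ is orthogonal to $e$ and constant along $e$. So with $b=\nu\cdot\partial_\nu X=\varphi(T-a\sigma)$,
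\[
\dv X=(n-a)\varphi-b,\qquad q(e\otimes dh,dX)=T\dv X-2(1-T)b .
\]
Now $dy=I-e\otimes dh$ and $|\nabla r|^2=1-\sigma$. Therefore \eqref{q1} and \eqref{q2} give
\[
\int\varphi\Big[(n-2-a)T+T^2+a\sigma\big(2-T-\tfrac a4(1-\sigma)\big)\Big]\le0 .
\]
To justify this, first multiply $\varphi$ by the square of a cut-off function of $r/R$. The additional terms are bounded by $C\int_{\{r\ge R\}}\varphi T$, which tends to zero.

Since $a\le5$, the last term in the bracket is at least $a\sigma(2\sigma-T)\ge-\frac58T^2$. Thus
\[
\tfrac38\int\varphi T^2\le\delta\int\varphi T\le C\delta
\]
by \eqref{finite}. Letting $\delta\to0$ shows that $T=0$. So $h$ is constant and $M$ is flat.

\section{Curvature estimates}

Theorem \ref{main} has the following local form.

\begin{theorem}
Let $X$ be a Riemannian manifold of dimension $n+1$ with $2\le n\le4$, let $X_0\subset X$ be compact, and let $v>0$. There is a constant $C$ such that every proper, stable minimal immersion $M^n\to X$ with volume at most $v$, whether one-sided or two-sided, has $|A|\le C$ over $X_0$. Consequently, any sequence of such immersions has a subsequence that converges smoothly on compact sets.
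\end{theorem}

\noindent\emph{Proof}: Suppose that the curvature over $X_0$ is unbounded along a sequence. Fix a precompact neighborhood of $X_0$. Rescale by $|A|$ at a point that maximizes the product of $|A|$ with the distance to the complement of this neighborhood (or that maximizes $|A|$, if the complement is empty). A subsequence converges to a complete, stable minimal immersion in $\R^{n+1}$ with $|A|=1$ at the origin. The monotonicity formula and the volume bound show that it has Euclidean volume growth. The product of its non-flat component with $\R^{4-n}$ contradicts Theorem \ref{main}. \qed

\section*{Appendix}

This appendix proves the compactness statement for functions that is used in Sections 4 and 5.

We need some facts about Almgren's $m$-valued $W^{1,2}$ maps on $\R^n$, which can be found in De Lellis and Spadaro \cite{DS1}. Such a map is approximately differentiable almost everywhere, its equal branches have equal differentials almost everywhere, and the chain rule holds. It agrees with a $C\lambda$-Lipschitz map off a set of measure $o(\lambda^{-2})$. The graph of a Lipschitz $m$-valued map is a current without boundary \cite{DS2}. By approximation, any two components $\phi,\psi$ of an $m$-valued $W^{1,2}$ map therefore obey
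\begin{equation}\tag{A.1}
\int\sum_i\big(\partial_k\phi^i\,\psi^i+\phi^i\,\partial_k\psi^i\big)=0,\qquad\int\sum_i\big(\partial_k\phi^i\,\partial_l\psi^i-\partial_l\phi^i\,\partial_k\psi^i\big)=0 .
\end{equation}

\medskip
\noindent\textbf{Proposition A:} \emph{Let $M_j$ be proper minimal immersions in $\R^{n+1}$ with locally bounded volumes. Let $\Omega_j\subset M_j$ be sets whose perimeters tend locally to zero and which converge as varifolds to $m[P]$, with $P$ a hyperplane. Let $\phi_j:M_j\to\R^k$ be locally bounded in $BV$. Then, along a subsequence or a given ultrafilter, there is an $m$-valued map on $P$ such that
\[
\int_{\Omega_j}g(x,\phi_j)\to\int_P\sum_ig(x,\phi^i)
\]
for bounded continuous $g$ with compact support in $x$. If $m=1$, the total variation is lower semicontinuous. If the $\phi_j$ are locally bounded in $H^1$, then the limit is locally $W^{1,2}$ and
\[
\int_{\Omega_j}g(x,\phi_j)\nabla\phi_j\to\int_P\sum_ig(x,\phi^i)\nabla\phi^i .
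\]
The same assertions hold locally in any open subset of $\R^{n+1}$.}

\medskip
\noindent\textbf{Proof of Proposition A:} There are three parts.

\Part1 We use the following form of Allard's strong constancy lemma \cite{Al}; see also \cite{DR}. Let $u_j\ge0$ be bounded in $L^1(\R^n)$ and supported in a fixed ball. Suppose that $\nabla u_j=\dv X_j+b_j$, where the measures $X_j$ tend to zero in total variation and the measures $b_j$ are bounded. Then $(u_j)$ is precompact in $L^1$.

Here is the argument. After a slight mollification, $u_j=v_j+w_j$ with $v_j=\Delta^{-1}\dv\dv X_j$ and $w_j=\Delta^{-1}\dv b_j$. The $w_j$ are precompact in $L^1_{loc}$. The $v_j$ tend to zero as distributions, and also in measure by the weak $L^1$ Calder\'on--Zygmund inequality. Their negative parts are bounded by $|w_j|$, and so tend to zero in $L^1_{loc}$. Hence $v_j\to0$ in $L^1_{loc}$.

\Part2 Take $P=\{x_{n+1}=0\}$. For bounded Lipschitz $g\ge0$ on $\R^k$, let $u_j^g(y)$ be the sum of $g(\phi_j)$ over the points of $\Omega_j$ above $y\in P$, weighted by a fixed cut-off function of $x_{n+1}$ that is 1 near 0. The Jacobian of the projection is $|\nu_{n+1}|$, and the tangent planes of $\Omega_j$ converge to $P$ in mean. Apply the identity $\int\nabla(\cdot)=0$ to the product of $1_{\Omega_j}g(\phi_j)$, the cut-off function and a test function of $y$. This shows that locally $\nabla u^g_j=\dv X_j+b_j$ as in Part 1. Here $b_j$ is the push-forward of the horizontal part of $\nabla(1_{\Omega_j}g(\phi_j))$, up to a term that tends to zero.

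So $u_j^g$ converges in $L^1_{loc}$ for $g=1$ and for a countable dense set of compactly supported $g$. The limit for $g=1$ is $m$. The local $L^1$ bound on $\phi_j$ keeps values from escaping to infinity. It follows that, off a set whose measure tends locally to zero, there are exactly $m$ points above $y$ near $P$, and that the unordered values of $\phi_j$ at these points converge in measure. This gives the first assertion. The distributional gradient of $\sum_ig(\phi^i)$ is the weak limit of $b_j$, which gives the lower semicontinuity.

\Part3 Suppose that the $\phi_j$ are locally bounded in $H^1$. By the Cauchy--Schwarz inequality, the push-forwards of $1_{\Omega_j}|d\phi_j|$ converge weakly to a function $w\in L^2_{loc}$. Then
\[
\Big|\nabla\sum_ig(\phi^i)\Big|\le\mathrm{Lip}(g)\,w .
\]
The distance between two unordered $m$-tuples is comparable to the supremum, over a countable set of 1-Lipschitz $g$, of the difference of these sums. So the limit map is locally $W^{1,2}$.

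The Cauchy--Schwarz inequality also shows that the limit of $\int_{\Omega_j}g(x,\phi_j)\nabla\phi_j$ has the form $\int_P\sum_ig(x,\phi^i)\,\Xi(x,\phi^i)$ for some function $\Xi$. Comparing this with the chain rule gives
\[
\sum_idg(\phi^i)\big(\nabla\phi^i-\Xi(x,\phi^i)\big)=0
\]
almost everywhere, for all $g$ in a countable dense subset of $C^1_c(\R^k)$. The differentials of $g$ at distinct points can be prescribed independently, and equal branches have equal differentials. So $\Xi(x,\phi^i)=\nabla\phi^i$, which is the last assertion. \qed

\end{document}
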